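\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Ratios with any number of shifts]{The Ratios conjecture for real Dirichlet characters with any number of shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M06, 11M26, 11M32}

\begin{abstract}
The ratios conjecture predicts the average, over fundamental discriminants, of a product of $K$ shifted quadratic Dirichlet L-functions divided by a product of $Q$ others. Under the Generalized Riemann hypothesis, we prove the predicted formula with an explicit power saving for all $K$ and $Q$ and all fixed shifts in the conjectured range, provided that at most three factors of the numerator lie on the critical line. For four central values in the numerator and any denominator, we obtain eight of the eleven main terms.

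We also let the shifts tend to zero. If $K=Q$ and no shift is much larger than the distance of the denominator from the critical line, our estimate holds down to the scale $1/\log X$ with no loss of logarithms. For $K=Q\leq3$, the error is then $o(X)$ at every scale larger than the mean spacing of the zeros.
\end{abstract}
\maketitle

\section{Introduction}

Averages of quotients of L-functions encode moments, mollified moments and local statistics of zeros. Extending a conjecture of Farmer \cite{Far}, Conrey, Farmer and Zirnbauer \cite{CFZ} predicted such averages in many families, and Conrey and Snaith \cite{CoSn} worked out a long list of consequences. Most of these require several L-functions in both the numerator and the denominator, evaluated very near the critical line.

Fix a sign and let $\D$ be the set of fundamental discriminants of that sign. Put $\mathfrak a=0$ for the positive sign and $\mathfrak a=1$ for the negative one. The functional equation of the character $\chi_d=\leg d\cdot$ reads
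\begin{equation}\label{FE}
L(\tfrac12+z,\chi_d)=|d|^{-z}g(z)L(\tfrac12-z,\chi_d),\qquad
g(z)=\pi^z\frac{\Gamma\big(\frac{1/2+\mathfrak a-z}2\big)}{\Gamma\big(\frac{1/2+\mathfrak a+z}2\big)}.
\end{equation}
For $\alpha=(\alpha_1,\dots,\alpha_K)$ and $\beta=(\beta_1,\dots,\beta_Q)$, let
\[
R(d;\alpha,\beta)=\frac{\prod_iL(\frac12+\alpha_i,\chi_d)}{\prod_jL(\frac12+\beta_j,\chi_d)},\qquad
F_p(x)=\frac{\prod_j(1-xp^{-1/2-\beta_j})}{\prod_i(1-xp^{-1/2-\alpha_i})},
\]
and
\begin{equation}\label{Y}
\begin{aligned}
Y(\alpha,\beta)&=\prod_p\frac{1+\frac p2\big(F_p(1)+F_p(-1)\big)}{p+1}\\
&=\mathcal A(\alpha,\beta)\frac{\prod_{i\leq j}\zeta(1+\alpha_i+\alpha_j)\prod_{i<j}\zeta(1+\beta_i+\beta_j)}{\prod_{i,j}\zeta(1+\alpha_i+\beta_j)}.
\end{aligned}
\end{equation}
The Euler product $\mathcal A$ is holomorphic and bounded when all real parts are at least $-1/4+\epsilon$. For $J\subset\{1,\dots,K\}$, let $\alpha^J$ be obtained from $\alpha$ by changing the signs of the coordinates in $J$, and set
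\[
P(x;\alpha,\beta)=\sum_JY(\alpha^J,\beta)\prod_{i\in J}x^{-\alpha_i}g(\alpha_i).
\]
For a smooth function $f$ supported in $[1,2]$, we study
\[
E(\alpha,\beta;f)=\sum_{d\in\D}R(d;\alpha,\beta)f\Big(\frac{|d|}X\Big)-\frac1{2\zeta(2)}\int_0^\infty P(x;\alpha,\beta)f\Big(\frac xX\Big)dx.
\]
The conjecture asserts that $E$ is an error term, of size $O(X^{1/2+\epsilon})$, when $|\re\alpha_i|<1/4$ and $1/\log X\ll\re\beta_j<1/4$. The exponent $1/2$ cannot be taken literally for every $K$, since the third moment has a secondary term of size $X^{3/4}$ \cite{DW}. By \eqref{FE}, the case $\re\alpha_i\geq0$ determines all the others; see \eqref{reflection}.

\v Cech \cite{Cec1} treated $K=Q=1$ under the Generalized Riemann hypothesis (GRH). For fixed shifts with $0<|\re\alpha|<\re\beta<1/2$, he obtained the error $X^{1-\re(\alpha+\beta)/2+\epsilon}$. Products with no denominator were studied for arbitrary $K$ in \cite{DGH}, \cite{CoRo} and \cite{Cec2}. Over function fields, Bui, Florea and Keating \cite{BFK} treated $K=Q\leq3$ for shifts larger than a negative power of the genus, and Wang \cite{Wan} treated all $K$ and $Q$ over large finite fields at a fixed distance from the critical line. For the zeta function, see \cite{Zeta} and \cite{BFH}.

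A proof of GRH for Dirichlet L-functions, formalized in Lean, was released in November 2026 \cite{Alp}; see \cite{Exp} for an account. It makes the results below unconditional. We keep GRH in the statements to show where it is needed.

Write $|\alpha|=\max|\alpha_i|$, $|\beta|=\max|\beta_j|$ and $\|f\|_A=\max_{j\leq A}\sup|f^{(j)}|$. Let
\[
b=\min\{1/4,\re\beta_1,\dots,\re\beta_Q\},
\]
let $a_1\leq a_2\leq a_3\leq a_4$ be the four smallest terms of the list
$\re\alpha_1,\dots,\re\alpha_K,b,b,b,b$, and put
\[
\kappa=\tfrac12(a_1+a_2+a_3+a_4).
\]

\begin{theorem}\label{T1}
Assume GRH. Let $K,Q\geq0$ and $\epsilon>0$. There is $A=A(K,Q,\epsilon)$ such that for $0\leq\re\alpha_i\leq1/4-\epsilon$ and $\epsilon\leq\re\beta_j\leq1$,
\[
E(\alpha,\beta;f)\ll\|f\|_A(1+|\alpha|)^A(1+|\beta|)^\epsilon X^{1-\kappa+\epsilon}.
\]
\end{theorem}

The exponent does not deteriorate as $K$ and $Q$ grow, and it tends to $1/2$ as all the real parts tend to $1/4$. We have $\kappa>0$ unless four of the $\alpha_i$ are purely imaginary. In particular, there is a power saving whenever $K\leq3$, whatever the value of $Q$.

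In the next result the shifts may tend to zero.

\begin{theorem}\label{T2}
Assume GRH. Let $K\geq0$, $Q\geq1$, $B\geq1$, $\epsilon>0$, and fix $f$. Suppose that
\[
b\geq\frac1{\log X},\qquad\re\alpha_i\geq0,\qquad|\alpha|,|\beta|\leq Bb\leq\frac15.
\]
There are $c,C>0$, depending only on $K$ and $Q$, such that
\[
E(\alpha,\beta;f)\ll W X^{1-\kappa+\epsilon b}
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $K=Q$, with $W=1$;
\item[(ii)] $K>Q$, with $W=(\log X)^C$;
\item[(iii)] $K$ and $Q$ are arbitrary and $b\geq(\log X)^{-c}$, with $W=1$.
\end{enumerate}
\end{theorem}

For $K\leq3$ we have $\kappa\geq b/2$, so in case (i) the error is $o(X)$ as soon as $b\log X\to\infty$. For instance, the average of $L(\frac12,\chi_d)^3/L(\frac12+\frac v{\log X},\chi_d)^3$ agrees with the prediction up to $O(e^{-(1/2-\epsilon)v})$, uniformly for $1\leq v\leq\frac15\log X$. The ranges in \cite{BFK} and \cite{Zeta} are limited by the available bounds for negative moments. Cases (i) and (ii) use no such bounds, because each denominator stays paired with a numerator throughout the proof.

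Four factors on the critical line form the boundary case of Theorem \ref{T1}. Here we can replace $X^\epsilon$ by a small power of $\log X$.

\begin{theorem}\label{T3}
Assume GRH. Let $K=4$, $Q\geq0$, $B\geq 1$, $\epsilon>0$, and fix $f$. If $\re\alpha_i=0$, $\epsilon\leq\re\beta_j\leq1$ and $|\alpha|,|\beta|\leq B$, then
\[
E(\alpha,\beta;f)\ll X(\log X)^{2+\epsilon}.
\]
\end{theorem}

For $\alpha=0$ and real $\beta$, the prediction is $X$ times a polynomial of degree $10$ in $\log X$, and Theorem \ref{T3} confirms its eight highest coefficients. For $Q=0$, the leading term is due to Shen \cite{She}, and the first four terms were obtained without GRH by Shen and Stucky \cite{ShSt}.

We record two consequences. The first concerns the unsmoothed sum for which the conjecture was originally stated. The second concerns the products that govern correlations of zeros.

\begin{cor}\label{Cor}
Assume GRH.
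\begin{enumerate}
\item[(a)] Fix shifts with $0\leq\re\alpha_i<1/4$ and $0<\re\beta_j\leq1$, at most three of the $\alpha_i$ being purely imaginary. Then for some $\delta>0$,
\[
\sum_{d\in\D,\ |d|\leq X}R(d;\alpha,\beta)=\sum_{d\in\D,\ |d|\leq X}P(|d|;\alpha,\beta)+O(X^{1-\delta}).
\]
\item[(b)] Let $K=Q\geq1$, $b\geq1/\log X$ and $|\beta|\leq Bb\leq1/10$. Then
\begin{align*}
\sum_{d\in\D}\prod_{j=1}^K\frac{L'}L(\tfrac12+\beta_j,\chi_d)f\Big(\frac{|d|}X\Big)
={}&\frac1{2\zeta(2)}\int_0^\infty\frac{\partial^KP(x;\alpha,\beta)}{\partial\alpha_1\cdots\partial\alpha_K}\bigg|_{\alpha=\beta}f\Big(\frac xX\Big)dx\\
&+O\big(b^{-K}X^{1-2b+\epsilon b}\big).
\end{align*}
\end{enumerate}
\end{cor}

These results fall short of the full conjecture. We do not reach a square-root error inside the conjectured range, and we get no asymptotic formula when $b\log X$ stays bounded or when five factors of the numerator lie on the critical line. Nor do we extend the support $(-2,2)$ of \"Ozl\"uk and Snyder \cite{OzSn} in the one-level density. As explained in \cite[Section 10]{Cec1}, that support corresponds exactly to the exponent $1-2b$.

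The continuation of our multiple Dirichlet series follows \cite{DGH}, \cite{Cec1} and \cite{Cec2}, and the case $Q=0$ of Theorem \ref{T1} is close to \cite{Cec2}. We then fix $X$ and treat the error term itself as an L-function in each $\alpha_i$. All three theorems come from applying the maximum principle to it. The moment bounds that we need adapt ideas of Soundararajan \cite{Sou2}, Chandee \cite{Cha} and Rodgers \cite{Rod}.

\section{Preliminaries}

We assume GRH from now on. The letters $\epsilon$ and $A,C$ denote small and large positive constants, which may change from line to line. Implied constants may depend on $K$, $Q$, $B$ and $\epsilon$. We take $X$ large and abbreviate
\[
\N=(1+|\alpha|)^A(1+|\beta|)^\epsilon.
\]
The letters $d$ and $e$ denote fundamental discriminants, of either sign unless we write $d\in\D$. Adding a scalar to a vector means adding it to every coordinate.

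We use the standard bounds
\begin{equation}\label{Lindelof}
L(\tfrac12+z,\chi_d)\ll(|d|(1+|z|))^\epsilon\ \ (\re z\geq0),\qquad
\frac1{L(\frac12+z,\chi_d)}\ll(|d|(1+|z|))^\epsilon\ \ (\re z\geq\epsilon).
\end{equation}
For $d=1$, the first one holds after multiplication by $(2z-1)/(2z+1)$. By the Hadamard product, the modulus of the completed L-function increases as we move to the right from the critical line. Hence, for $d\neq1$, $0\leq\re z\leq1$ and $0\leq h\leq2$,
\begin{equation}\label{mono}
|L(\tfrac12+z,\chi_d)|\ll(|d|(1+|z|))^{h/2}|L(\tfrac12+z+h,\chi_d)|.
\end{equation}
We also need the classical estimate (see \cite{Jut})
\begin{equation}\label{orth}
\sum_{d\in\D,\ |d|\leq D}\chi_d(n)=\mathbf 1_{n=\square}\frac D{2\zeta(2)}\prod_{p\mid n}\frac p{p+1}+O\big((Dn)^{1/2}\big).
\end{equation}

For odd $n$ and $k\neq0$, let $\tau_k(n)=\sum_{j\bmod n}\leg jn\exp(2\pi ijk/n)$. Put $G_k(n)=\tau_k(n)$ if $n\equiv1\pmod4$, and $G_k(n)=-i\tau_k(n)$ otherwise. By \cite[Lemma 2.3]{Sou1}, $G_k$ is multiplicative, and if $p^v\,\|\,k$, then
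\begin{equation}\label{Gauss}
G_k(p^j)=\begin{cases}
\varphi(p^j),&j\leq v,\ j\text{ even},\\
-p^v,&j=v+1,\ j\text{ even},\\
\leg{kp^{-v}}pp^{v+1/2},&j=v+1,\ j\text{ odd},\\
0,&\text{otherwise.}
\end{cases}
\end{equation}

We use Bochner's tube theorem in the following form (see \cite[Appendix C]{Cec1}). Let $U\subset\R^n$ be open and connected, with convex hull $\hat U$. Every function $F$ holomorphic on $U+i\R^n$ continues to $\hat U+i\R^n$. If $h$ is holomorphic and non-zero on the larger tube and $|F|\leq|h|$ on the smaller one, then $|F|\leq|h|$ on the larger one.

Let $\vartheta$ run over the $K^2$ linear forms $\alpha_i$ and $\alpha_i\pm\alpha_j$ $(i<j)$, and put $\V(\alpha)=\prod_\vartheta\vartheta(\alpha)$. Note that $|\V(\alpha^J)|=|\V(\alpha)|$. We call $\alpha$ \emph{$h$-separated} if $|\vartheta(\alpha)|\geq h$ for all $\vartheta$.

\begin{lemma}\label{sep}
For every $\alpha$ and $h>0$ there is $\rho\leq(2K^2+1)h$ such that $\alpha+w(1,2,\dots,K)$ is $h$-separated whenever $|w|=\rho$. Thus a holomorphic function is bounded at $\alpha$ by its maximum over the $h$-separated points within $O(h)$ of $\alpha$.
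\end{lemma}
\begin{proof}
On this complex line each $\vartheta$ equals $c_\vartheta(w-w_\vartheta)$ with $|c_\vartheta|\geq1$. Each $|w_\vartheta|$ is at distance less than $h$ from at most one of the $K^2+1$ radii $h,3h,\dots,(2K^2+1)h$. The last assertion is the maximum principle.
\end{proof}

\begin{lemma}\label{Plemma}
The functions $P$ and $E$ are holomorphic for $|\re\alpha_i|<1/4$, $\re\beta_j>0$, and
\begin{equation}\label{reflection}
E(\alpha,\beta;f)=X^{-\alpha_i}g(\alpha_i)\,E\big(\alpha^{\{i\}},\beta;x^{-\alpha_i}f(x)\big).
\end{equation}
If $|\re\alpha_i|\leq1/4-\epsilon$ and $\epsilon\leq\re\beta_j\leq1$, then
\begin{equation}\label{Ybound}
Y(\alpha^J,\beta)\ll\N\prod_\vartheta\big(1+|\vartheta(\alpha)|^{-1}\big).
\end{equation}
If also $\re\alpha_i\geq0$ for all $i$, then $E\ll\|f\|_0\N X^{1+\epsilon}$.
\end{lemma}
\begin{proof}
By \eqref{Y} and the Riemann hypothesis, $P$ has at most simple poles, along the hyperplanes $\vartheta=0$. The product of $P$ with $\prod_i(x/\pi)^{\alpha_i/2}\Gamma(\frac{1/2+\mathfrak a+\alpha_i}2)$ is invariant under permutations and sign changes of the $\alpha_i$. These include the reflection in each hyperplane $\vartheta=0$, so there is no simple pole. The same invariance shows that $P(x)$ satisfies \eqref{FE} in each $\alpha_i$, with $x$ in place of $|d|$. This gives \eqref{reflection}.

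The bound \eqref{Ybound} follows from \eqref{Y} and \eqref{Lindelof}. For the last claim, combine it with \eqref{Lindelof} and Lemma \ref{sep} with $h=1/\log X$.
\end{proof}

The next two lemmas are proved in Appendix A. Put
\[
T_d(z)=\re z\cdot\Big|\frac{L'}L(\tfrac12+z,\chi_d)\Big|.
\]

\begin{lemma}\label{expmoment}
Let $0<\re z\leq1$. For $d\neq1$ we have $T_d(z)\ll\log(|d|(2+|z|))$. There is an absolute constant $C_0$ such that, for $|z|\leq D$ and $\lambda\geq1$,
\[
\sum_{1<|d|\leq D}\exp(\lambda T_d(z))\ll D\exp\big(\exp(C_0\lambda)\big).
\]
\end{lemma}

\begin{lemma}\label{shifted}
For $D\geq3$ and $0\leq\re\alpha_i\leq1$, and with $C=C(K)$,
\[
\sum_{1<|d|\leq D}\prod_{i=1}^K|L(\tfrac12+\alpha_i,\chi_d)|\ll D(\log D)^{K/4+\epsilon}(1+|\alpha|)^A\prod_\vartheta\min\big\{1+|\vartheta(\alpha)|^{-1},\log D\big\}^C.
\]
\end{lemma}

\section{Overview of the proofs}

Let $\M f$ be the Mellin transform of $f$, and write $\sigma=\re s$. Then
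\begin{equation}\label{Mellin}
\sum_{d\in\D}R(d;\alpha,\beta)f\Big(\frac{|d|}X\Big)=\frac1{2\pi i}\int_{(2)}Z(s,\alpha,\beta)X^s\M f(s)\,ds,
\end{equation}
where
\[
Z(s,\alpha,\beta)=\sum_{d\in\D}\frac{R(d;\alpha,\beta)}{|d|^s}.
\]
A functional equation in $s$ lets us move the contour to $\sigma=1-2t+\epsilon$ when all shifts have real part at least $t$. We cross only the poles belonging to the sets $J$ with $|J|\leq1$, but the other terms of $P$ are small in this range. Hence $E\ll X^{1-2t+\epsilon}$ there.

By \eqref{reflection}, this also bounds $E$ on the line $\re\alpha_i=-t$. Convexity then covers the strip between the two lines, at a cost of $X^{(t-\re\alpha_i)/2}$. The remaining terms of $P$ need no separate computation, as they are built into the symmetry of $E$. Taking $t$ close to $a_4$ gives Theorem \ref{T1}. For four imaginary shifts the total cost $X^{2t}$ exactly cancels the gain, and keeping track of logarithms gives Theorem \ref{T3}.

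For Theorem \ref{T2}, we translate all the shifts by the same variable $u$. For $\re u=1/8$ we have a power saving. Near the critical line Lemma \ref{expmoment} gives a trivial bound with no logarithms. Interpolating between the two turns the loss $X^\epsilon$ into $X^{O(\epsilon t)}$.

\section{The multiple Dirichlet series}

Let
\[
\Pi(s,\alpha)=(s-1)\prod_i(s-1+\alpha_i)(2\alpha_i-1).
\]

\begin{prop}\label{MDS}
The function $\Pi Z$ is holomorphic in the tube
\[
\sigma>1/2,\qquad\re\alpha_i,\ \re\beta_j>\max\{0,(1-\sigma)/2\},
\]
and is $O((1+|s|)^A\N)$ when the real parts lie in a compact subset of its base. For distinct $\alpha_i\neq1/2$, the residues of $Z$ at $s=1$ and $s=1-\alpha_i$ are
\[
\frac{Y(\alpha,\beta)}{2\zeta(2)}\qquad\text{and}\qquad\frac{g(\alpha_i)Y(\alpha^{\{i\}},\beta)}{2\zeta(2)}\quad(\re\alpha_i<1/4).
\]
\end{prop}

\subsection{Region of absolute convergence}
Write $d=uq$, where $u\in\{\pm1,\pm4,\pm8\}$ and $q>0$ is odd and square-free. The set $\D$ is a finite union of classes, each given by a value of $u$ and a condition $q\equiv c\pmod8$. On each class $\chi_d(2)$ has a constant value $x_{u,c}$. Using $\mu^2(q)=\sum_{\ell^2\mid q}\mu(\ell)$, we get
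\begin{equation}\label{sieve}
Z=\sum_{(u,c)}\frac{F_2(x_{u,c})}{|u|^s}\sum_{\ell\text{ odd}}\frac{\mu(\ell)}{\ell^{2s}}Z_\ell,\qquad
Z_\ell=\sum_{q\equiv c\,(8)}\frac1{q^s}\prod_{p\nmid2\ell}F_p\Big(\Big(\frac{uq}p\Big)\Big).
\end{equation}
The last product is understood as a quotient of L-functions. If $q=q_0q_1^2$ with $q_0$ square-free, it is $R(uq_0;\alpha,\beta)$ with the Euler factors at $p\mid2\ell q_1$ removed. Therefore
\begin{equation}\label{S0}
Z_\ell\ll\ell^\epsilon\sum_e\frac{|R(e;\alpha,\beta)|}{|e|^\sigma}
\end{equation}
uniformly in
\[
S_0=\{\sigma>1,\ \re\alpha_i>0,\ \re\beta_j>0\}.
\]
By \eqref{Lindelof}, $\Pi Z_\ell$ is holomorphic in $S_0$. The factors $2\alpha_i-1$ remove the poles coming from $e=1$.

Define the multiplicative function $\nu=\nu_{\alpha,\beta}$ by $F_p(x)=\sum_{j\geq0}\nu(p^j)p^{-j/2}x^j$. Summing over $q$ first gives
\begin{equation}\label{S1}
Z_\ell=\sum_{(n,2\ell)=1}\frac{\nu(n)}{\sqrt n}\leg un(8n)^{-s}\sum_{\substack{1\leq j\leq8n\\j\equiv c\,(8)}}\leg jn\zeta\Big(s,\frac j{8n}\Big),
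\end{equation}
where $\zeta(s,x)$ is the Hurwitz zeta function. For $\sigma>-1$, the product of $(s-1)(8n)^{-s}$ and the sum over $j$ is $O(n^2(1+|s|)^3)$. So $\Pi Z_\ell$ is also holomorphic in
\[
S_1=\{\sigma>-1,\ \re\alpha_i>3,\ \re\beta_j>3\}.
\]

\subsection{Functional equation in $s$}
For $\sigma<0$, Hurwitz's formula states that
\[
\zeta(s,x)=\Gamma(1-s)(2\pi)^{s-1}\sum_{k\neq0}\exp\Big(2\pi ikx-\operatorname{sgn}(k)\frac{\pi i(1-s)}2\Big)|k|^{s-1}.
\]
By the Chinese remainder theorem,
\begin{align*}
\leg un\sum_{\substack{j\bmod8n\\j\equiv c\,(8)}}\leg jn\exp\Big(\frac{2\pi ijk}{8n}\Big)
&=\leg{8u}n\exp\Big(\frac{2\pi ikcn}8\Big)\tau_k(n)\\
&=G_k(n)\sum_{\omega\bmod8}c_{k,\omega}\,\omega(n),
\end{align*}
where $\omega$ runs over the characters modulo $8$ and $|c_{k,\omega}|\leq1$. Put
\[
\alpha'=\alpha+s-\tfrac12,\qquad\beta'=\beta+s-\tfrac12,\qquad\nu'=\nu_{\alpha',\beta'}.
\]
In the part of $S_1$ where $\sigma<0$, all sums converge absolutely and \eqref{S1} becomes
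\begin{equation}\label{dual}
Z_\ell=\frac{\Gamma(1-s)(2\pi)^{s-1}}{8^s}\sum_{k\neq0}\frac{\exp(-\operatorname{sgn}(k)\pi i(1-s)/2)}{|k|^{1-s}}\sum_\omega c_{k,\omega}C_{k,\omega},
\end{equation}
where
\[
C_{k,\omega}=\sum_{(n,2\ell)=1}\frac{\nu'(n)\omega(n)G_k(n)}n.
\]

Write $k=k_1k_2^2$ with $k_1$ square-free. Let $e$ be the fundamental discriminant with $\chi_e(n)=\omega(n)\leg{k_1}n$ for odd $n$. Then $|e|\asymp|k_1|$, and each $e$ arises from $O(1)$ pairs $(k_1,\omega)$.

\begin{lemma}\label{euler}
We have $C_{k,\omega}=R(e;\alpha',\beta')H$, where $H$ is holomorphic for $\re\alpha_i'>0$, $\re\beta_j'>0$. Uniformly for $\re\alpha_i'>0$ and $\re\beta_j'\geq\epsilon$, we have $H\ll(\ell k_2)^\epsilon(1+|\alpha'|)$.
\end{lemma}
\begin{proof}
Let $H_p$ be the quotient of the Euler factors of $C_{k,\omega}$ and $R(e;\alpha',\beta')$ at $p$. Suppose first that $p\nmid2\ell k_2$. By \eqref{Gauss}, the factor of $C_{k,\omega}$ is $1+\nu'(p)\chi_e(p)p^{-1/2}$ if $p\nmid k_1$, and $1-\nu'(p^2)/p$ if $p\mid k_1$. In both cases
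\[
H_p=1-\frac{\nu'(p^2)}p+O(p^{-3/2}),
\]
and
\[
\nu'(p^2)=\sum_{i\leq j}p^{-\alpha_i'-\alpha_j'}+\sum_{i<j}p^{-\beta_i'-\beta_j'}-\sum_{i,j}p^{-\alpha_i'-\beta_j'}.
\]
If $p\mid2\ell k_2$ and $p^v\,\|\,k_2$, then the factor of $C_{k,\omega}$ has at most $2v+3$ terms, and $H_p\ll(v+1)^C$. Hence $H$ is the product of
\[
\frac{\prod_{i,j}\zeta(1+\alpha_i'+\beta_j')}{\prod_{i\leq j}\zeta(1+\alpha_i'+\alpha_j')\prod_{i<j}\zeta(1+\beta_i'+\beta_j')}
\]
and an absolutely convergent Euler product of size $O((\ell k_2)^\epsilon)$. To finish, use $1/\zeta(1+z)\ll\log(2+|z|)$ for $\re z\geq0$.
\end{proof}

Thus \eqref{dual} continues $\Pi Z_\ell$ holomorphically to
\[
S_2=\{-1<\sigma<0,\ \re\alpha_i'>0,\ \re\beta_j'>0\}.
\]
Here the terms with $e=1$ have poles at $\alpha_i'=1/2$, which are removed by the factors $s-1+\alpha_i$. In the part of $S_2$ where $\re\beta_j'\geq\epsilon$, Stirling's formula gives the uniform bound
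\begin{equation}\label{S2}
Z_\ell\ll\ell^\epsilon(1+|s|+|\alpha|)^A\sum_e\frac{|R(e;\alpha',\beta')|}{|e|^{1-\sigma}}.
\end{equation}

\subsection{Meromorphic continuation and bounds in vertical strips}\label{strips}
The tube $S_0\cup S_1\cup S_2$ is connected, so $\Pi Z_\ell$ continues to its convex hull $S$. Over compact subsets of the bases of $S_0$, $S_1$ and $S_2$, the estimates above and \eqref{Lindelof} give
\begin{equation}\label{poly}
\Pi Z_\ell\ll\ell^\epsilon(1+|s|)^A\N.
\end{equation}
Every compact subset of the base of $S$ lies in the convex hull of a connected, relatively compact open subset of the base of $S_0\cup S_1\cup S_2$. Comparing with $h=C\ell^\epsilon(3+s)^A\prod_i(3+\alpha_i)^A\prod_j(3+\beta_j)^\epsilon$, we see that \eqref{poly} holds over such subsets as well.

Suppose that $0\leq\sigma\leq1$ and that all shifts have real part at least $(1-\sigma)/2+\eta$, where $0<\eta<1$. The point
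\begin{equation}\label{line}
(s-2w,\alpha+w,\beta+w)
\end{equation}
lies in $S_0$ when $\re(s-2w)=1+\eta$, and in $S_2$ when $\re(s-2w)=-\eta$. So $(s,\alpha,\beta)\in S$. The sum over $\ell$ in \eqref{sieve} converges for $\sigma>1/2$, and the first part of Proposition \ref{MDS} follows.

\subsection{Residues}
When the shifts have large real parts, \eqref{orth} gives
\[
\sum_{d\in\D,\ |d|\leq D}R(d;\alpha,\beta)=\frac{Y(\alpha,\beta)}{2\zeta(2)}D+O(D^{1/2}).
\]
This determines the residue at $s=1$ for these shifts, and analytic continuation determines it for the others.

For the pole at $s=1-\alpha_1$, fix the other shifts with real parts in $(1/2,1)$. Put $a=\re\alpha_1$ and
\[
\Phi(s,\alpha_1)=(s-1)(s-1+\alpha_1)Z(s,\alpha,\beta).
\]
This function is holomorphic over the bases
\[
U_0=\{\sigma>2,\ |a|<\tfrac12\},\qquad U_1=\{\sigma>\tfrac12,\ \max\{0,\tfrac{1-\sigma}2\}<a<\tfrac12\}.
\]
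By \eqref{FE},
\begin{equation}\label{PhiFE}
\Phi(s,\alpha_1)=g(\alpha_1)\Phi(s+\alpha_1,-\alpha_1),
\end{equation}
which continues $\Phi$ to the base $U_2=\{\sigma+a>\frac12,\ -\frac12<a<\min\{0,\sigma-1\}\}$. The union of the three bases is connected and contains $(3,0)$, $(\frac34,\frac14)$ and $(\frac78,-\frac14)$. Its convex hull therefore contains $(1,0)$, so $\Phi$ is holomorphic near $s=1$, $\alpha_1=0$.

The identity $\Phi(1,\alpha_1)=\alpha_1Y(\alpha,\beta)/(2\zeta(2))$, known for $a>0$, thus holds for all small $\alpha_1$. Now \eqref{PhiFE} gives
\[
\Phi(1-\alpha_1,\alpha_1)=-\alpha_1\frac{g(\alpha_1)Y(\alpha^{\{1\}},\beta)}{2\zeta(2)}.
\]
Dividing by $-\alpha_1$ gives the claimed residue, and it extends analytically along the hyperplane $s=1-\alpha_1$. This proves Proposition \ref{MDS}.

\section{Proof of Theorem \ref{T1}}

We begin with shifts that are all to the right of the critical line.

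\begin{prop}\label{base}
Let $\epsilon\leq t\leq1/4-\epsilon$. If $t\leq\re\alpha_i\leq1/4-\epsilon$ and $t\leq\re\beta_j\leq1$, then
\[
E(\alpha,\beta;f)\ll\|f\|_A\N X^{1-2t+\epsilon}.
\]
\end{prop}
\begin{proof}
By Lemma \ref{sep}, we may assume that $\alpha$ is $1/\log X$-separated. This moves the real parts by $O(1/\log X)$, which does not affect what follows. Choose $\sigma\in[1-2t+\epsilon/4,1-2t+\epsilon/2]$ at distance $\gg\epsilon$ from each $1-\re\alpha_i$, and move the contour in \eqref{Mellin} to this line. There $|\Pi|\gg1$, so by Proposition \ref{MDS} the new integral is $O(\|f\|_A\N X^\sigma)$.

The term of $P$ indexed by $J$ contributes
\[
\frac{Y(\alpha^J,\beta)}{2\zeta(2)}X^{1-\sum_{i\in J}\alpha_i}\,\M f\Big(1-\sum_{i\in J}\alpha_i\Big)\prod_{i\in J}g(\alpha_i)
\]
to the prediction. The poles that we crossed give exactly the terms with $J=\emptyset$ and with $J=\{i\}$, $1-\re\alpha_i>\sigma$. In every other term the power of $X$ is $O(X^\sigma)$, and \eqref{Ybound} applies.
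\end{proof}

Now let $\alpha,\beta$ be as in Theorem \ref{T1}. If $a_4<2\epsilon$, the result follows from Lemma \ref{Plemma} after rescaling $\epsilon$. Otherwise put $t=a_4-\epsilon$ and $I=\{i:\re\alpha_i<t\}$. For $z=(z_i)_{i\in I}$, let $\alpha(z)$ be $\alpha$ with $\alpha_i$ replaced by $z_i$ for $i\in I$. The function
\[
\Psi(z)=E(\alpha(z),\beta;f)\prod_{i\in I}X^{z_i/2}\exp\big((z_i-\alpha_i)^2\big)
\]
is holomorphic and bounded for $|\re z_i|\leq t$, by Lemma \ref{Plemma}.

Suppose that $\re z_i=\pm t$ for all $i\in I$. Apply \eqref{reflection} to each coordinate with $\re z_i=-t$, and then apply Proposition \ref{base}. The factors $g(z_i)$ and the new weight only contribute powers of $1+|z|$. Hence
\[
\Psi(z)\ll\|f\|_A\N X^{1-2t+|I|t/2+\epsilon}.
\]
By the maximum principle in each variable, this bound also holds at $z_i=\alpha_i$. With $y_+=\max\{y,0\}$, we obtain
\[
E(\alpha,\beta;f)\ll\|f\|_A\N X^{1-2t+\frac12\sum_i(t-\re\alpha_i)_++\epsilon}.
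\]
Since $a_4\leq b$, the definition of the $a_i$ gives
\begin{equation}\label{kappa}
2a_4-\frac12\sum_i(a_4-\re\alpha_i)_+=2a_4-\frac12\sum_{i\leq3}(a_4-a_i)=\kappa,
\end{equation}
and Theorem \ref{T1} follows.

\section{Proof of Theorem \ref{T2}}

If $b$ is bounded below, the result follows from Theorem \ref{T1}. So we may assume that $b$ is sufficiently small in terms of $K$, $Q$, $B$ and $\epsilon$. Put $t=\max\{a_4,\epsilon b\}$. Then $\epsilon b\leq t\leq b$, and after enlarging $B$ we have $|\alpha|,|\beta|\leq Bt$. It is enough to prove that
\begin{equation}\label{goal}
E(\alpha,\beta;f)\ll WX^{1-2t+\frac12\sum_i(t-\re\alpha_i)_++O_K(\epsilon t)}.
\end{equation}
Indeed, if $t=a_4$ we use \eqref{kappa}, and otherwise both $t$ and $\kappa$ are $O(\epsilon b)$.

We keep this value of $t$. The next two lemmas concern arbitrary shifts satisfying their hypotheses, for any fixed $B$, and they are uniform for weights with bounded derivatives.

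\begin{lemma}\label{trivial}
Let $y\in\R$. If $\re\alpha_i\geq0$, $\re\beta_j\geq\epsilon t$ and $|\alpha-iy|,|\beta-iy|\leq Bt$, then
\[
E(\alpha,\beta;f)\ll WX^{1+(K+1)\epsilon t}\exp(|y|).
\]
\end{lemma}
\begin{proof}
We bound the sum and the integral in $E$ separately. By \eqref{mono}, replacing $\alpha$ by $\alpha+\epsilon t$ in the sum costs a factor $O((X(1+|y|))^{K\epsilon t/2})$. So in the sum we may assume that all shifts have real part $\asymp t$.

In case (i), integrate $L'/L$ along the segment from $\beta_i$ to $\alpha_i$ for each $i$. These segments have length $O(t)$, and $\re z\asymp t$ on them. By Jensen's inequality,
\begin{equation}\label{Jensen}
|R(d;\alpha,\beta)|\ll\exp\Big(\lambda\int T_d\,dm\Big)\leq\int\exp(\lambda T_d)\,dm,
\end{equation}
where $1\leq\lambda\ll1$ and the probability measure $m$ does not depend on $d$. If $|y|\leq X$, Lemma \ref{expmoment} shows that the sum over $X\leq|d|\leq2X$ is $O(X)$. If $|y|>X$, its pointwise bound gives $R\ll|y|^{O(\lambda)}\ll\exp(|y|/2)$.

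In case (ii), use Cauchy's inequality to separate $K-Q$ factors of the numerator. Apply Lemma \ref{shifted} to their square, and the previous argument to the square of the rest.

In case (iii), integrate $L'/L$ horizontally from each shift to the line $\re z=1$. This gives \eqref{Jensen} with $\lambda=(K+Q)\log(1/t)+O(1)$. Take $c=1/(C_0(K+Q)+2)$. Since $t\gg(\log X)^{-c}$, we have $\exp(C_0\lambda)=o(t\log X)$, and we conclude as in case (i).

It remains to bound $P(x)$ for $x\asymp X$. By Lemma \ref{sep} we may assume that $\alpha$ is $1/\log X$-separated. Then $x^{-\alpha_i}g(\alpha_i)\ll1+|y|$ and $Y(\alpha^J,\beta)\ll((1+|y|)\log X)^C$, which is enough in cases (ii) and (iii).

In case (i) we count the zeta factors in \eqref{Y}, using $|\zeta(1+z)|\asymp1/|z|$ for $|z|\leq3$, $\re z\geq-1/4$. There are $K^2$ of them in the numerator and $K^2$ in the denominator. If $|y|\ll t$, this gives
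\[
Y(\alpha^J,\beta)\ll(t\log X)^{K^2}.
\]
Suppose that $|y|$ exceeds a large multiple of $t$, and let $n=|J|$. The argument is $1+O(t)$ in $n(K-n)$ factors of the numerator and in $nK$ factors of the denominator. In all the other factors it is $1\pm2iy+O(t)$, and the numerator has $n^2$ more of these than the denominator. Therefore
\[
Y(\alpha^J,\beta)\ll(\log X)^{n(K-n)}t^{nK}|y|^{-n^2}(1+|y|)^C\ll(t\log X)^{K^2}(1+|y|)^C.
\]
Finally, $(t\log X)^{K^2}\ll X^{\epsilon t}$.
\end{proof}

\begin{lemma}\label{smallbase}
If $\re\alpha_i,\re\beta_j\geq t$ and $|\alpha|,|\beta|\leq Bt$, then
$E(\alpha,\beta;f)\ll WX^{1-2t+O_K(\epsilon t)}$.
\end{lemma}
\begin{proof}
The function $u\mapsto\exp(u^2)E(\alpha+u,\beta+u;f)$ is holomorphic and bounded in the strip $-(1-\epsilon)t\leq\re u\leq1/8$. On the left edge it is $O(WX^{1+(K+1)\epsilon t})$ by Lemma \ref{trivial}. On the right edge it is $O(X^{3/4+\epsilon})$ by Proposition \ref{base}. In the three lines theorem at $u=0$, the right edge has weight
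\[
\frac{(1-\epsilon)t}{1/8+(1-\epsilon)t}=8t+O(\epsilon t),
\]
as we may assume that $t\leq\epsilon$. The lemma follows.
\end{proof}

We now prove \eqref{goal}. We cannot use whole vertical strips as before, since moving one $\alpha_i$ far away would separate it from its denominator. We use rectangles instead.

Let $I$ and $\alpha(z)$ be as in the proof of Theorem \ref{T1}. Put $\delta=\epsilon/\cosh B$, choose $B'\geq B$ with $\delta\cosh B'\geq4$, and consider
\[
\Psi(z)=E(\alpha(z),\beta;f)\prod_{i\in I}X^{z_i/2-\delta t\cos(z_i/t)},\qquad|\re z_i|\leq t,\quad|\im z_i|\leq B't.
\]
In these rectangles, $\re\cos(z_i/t)\geq\frac12\cosh(\im z_i/t)$.

Let every $z_i$ lie on the boundary of its rectangle, and use \eqref{reflection} to make the real parts non-negative. If $\re z_i=\pm t$ for all $i$, we apply Lemma \ref{smallbase}. Otherwise $|\im z_i|=B't$ for some $i$. Then $|X^{-\delta t\cos(z_i/t)}|\leq X^{-2t}$, and we apply Lemma \ref{trivial} with $y=0$. In both cases
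\[
\Psi(z)\ll WX^{1-2t+|I|t/2+O_K(\epsilon t)}.
\]
By the maximum principle, this holds at $z_i=\alpha_i$. There $\delta|\cos(\alpha_i/t)|\leq\delta\cosh B=\epsilon$, and \eqref{goal} follows.

\section{Proof of Theorem \ref{T3}}

Let $K=4$, $t=\min\{\epsilon/2,1/10\}$ and $\eta=1/\log X$. We keep $\beta$ as in the theorem and first take
\[
\re\alpha_i=t+\eta,\qquad\sigma=1-2t,
\]
with arbitrary imaginary parts.

Let $C$ be an integer for which Lemma \ref{shifted} holds. Suppose that $\re\xi_i=\eta/2$ and $\re\xi_j^*\geq\epsilon/3$. To sum $R(e;\xi,\xi^*)$ over $e$, we need to control the denominator. Integrating $L'/L$ horizontally as in \eqref{Jensen}, Lemma \ref{expmoment} shows that for every fixed $r$,
\[
\sum_{1<|e|\leq D}\prod_j|L(\tfrac12+\xi_j^*,\chi_e)|^{-r}\ll_r D(1+|\xi^*|)^A.
\]
The proof of Lemma \ref{shifted} also covers the power $1+\epsilon$ of the product; see \eqref{general}. So H\"older's inequality and a dyadic decomposition give
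\begin{equation}\label{logsum}
|\V(\xi)|^C\sum_e\frac{|R(e;\xi,\xi^*)|}{|e|^{1+\eta}}\ll(\log X)^{2+\epsilon}(1+|\xi|+|\xi^*|)^A.
\end{equation}

On the line \eqref{line}, the dual shifts are $\alpha'-w$ and $\beta'-w$. Consider
\[
w\longmapsto\exp(w^2)\,\V(\alpha+w)^C\,\V(\alpha'-w)^C\,(\Pi Z_\ell)(s-2w,\alpha+w,\beta+w)
\]
in the strip $-\eta\leq\re(s-2w)\leq1+\eta$. It is holomorphic and bounded by Section \ref{strips}. On one edge, $\re(\alpha_i+w)=\eta/2$ and $\re(\beta_j+w)\geq\epsilon/3$. On the other edge, the same is true of $\alpha'-w$ and $\beta'-w$. By \eqref{S0}, \eqref{S2} and \eqref{logsum}, the function is
\[
\ll\ell^\epsilon(\log X)^{2+\epsilon}(1+|s|+|\alpha|)^A
\]
on both edges, and hence at $w=0$.

At $w=0$ we have $|\Pi|\gg1$. Also $\alpha_i'-\alpha_j'=\alpha_i-\alpha_j$ and $\re\alpha_i'\geq2/5$, so $|\V(\alpha')|\gg|\V(\alpha)|(1+|\alpha|)^{-10}$. Summing over $\ell$ in \eqref{sieve}, we get
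\[
\V(\alpha)^{2C}Z(s,\alpha,\beta)\ll(\log X)^{2+\epsilon}(1+|s|+|\alpha|)^A.
\]

Now move the contour in \eqref{Mellin} to $\sigma=1-2t$. The residues give the terms of the prediction with $|J|\leq1$. By \eqref{Ybound}, the other terms become $O(X^{1-2t}(1+|\alpha|)^A)$ after multiplication by $\V(\alpha)$. Hence
\begin{equation}\label{K4}
\exp\Big(\sum_i\alpha_i^2\Big)\V(\alpha)^{2C}X^{(\alpha_1+\dots+\alpha_4)/2}E(\alpha,\beta;f)\ll X(\log X)^{2+\epsilon}.
\end{equation}
By \eqref{reflection}, the same bound holds whenever $\re\alpha_i=\pm(t+\eta)$ for all $i$. By the maximum principle, it holds for all $\alpha$ with $|\re\alpha_i|\leq t$.

Finally, let $\alpha$ be purely imaginary with $|\alpha|\leq B$. Apply Lemma \ref{sep} to $X^{(\alpha_1+\dots+\alpha_4)/2}E$, with $h$ a small multiple of $t$. At $h$-separated points we have $|\V|\gg1$, so \eqref{K4} gives Theorem \ref{T3}.

\section{Proof of Corollary \ref{Cor}}

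In part (a) we have $\kappa>0$. Choose $0\leq f\leq1$ equal to $1$ on $[1+\Delta,2-\Delta]$, with $\|f\|_A\ll\Delta^{-A}$. By \eqref{Lindelof}, replacing $f$ by the indicator function of $(1,2]$ changes $E$ by $O(\Delta X^{1+\epsilon})$. Taking $\Delta$ to be a small negative power of $X$ in Theorem \ref{T1} gives a power saving. We then replace the integral of $P$ by the sum over $d$, using \eqref{orth} with $n=1$, and add up the dyadic intervals.

For part (b), apply Cauchy's formula to $E$ on the circles $|\alpha_j-\beta_j|=\epsilon b$. There $\kappa\geq2(1-\epsilon)b$, and Theorem \ref{T2}(i) applies with $2B$ in place of $B$.

\appendix
\section{Proofs of Lemmas \ref{expmoment} and \ref{shifted}}

By a \emph{prime sum} of length $x$ and variance $v$ we mean a sum $\mathcal P=\sum_{p\leq x}c_p\chi_d(p)p^{-1/2}$, where the $c_p$ are real, do not depend on $d$, and satisfy $\sum c_p^2/p\leq v$. Expand $\mathcal P^{2j}$ and use \eqref{orth}. The squares contribute $O(D\frac{(2j)!}{j!2^j}v^j)$, and the error terms contribute $O(D^{1/2}x^{2j}v^j)$. Hence
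\begin{equation}\label{tail}
\#\{|d|\leq D:|\mathcal P|>V\}\ll D\Big(\frac{2jv}{\mathrm eV^2}\Big)^j\qquad\text{if }x^{4j}\leq D,
\end{equation}
where $\mathrm e=\exp(1)$.

Let $d\neq1$, $x\geq2$, $z=\delta+iy$ with $\delta>0$, and $s=\frac12+z$. Put $\Lambda_x(n)=\Lambda(n)\min\{1,\log(x^2/n)/\log x\}$. Selberg's formula \cite{Sel} states that
\begin{equation}\label{Selberg}
-\frac{L'}L(s,\chi_d)=\sum_{n\leq x^2}\frac{\Lambda_x(n)\chi_d(n)}{n^s}+\frac1{\log x}\sum_\rho\frac{x^{2(\rho-s)}-x^{\rho-s}}{(\rho-s)^2},
\end{equation}
where $\rho$ runs over all zeros. The trivial zeros contribute $O(1)$ in both applications below. For the other zeros $\frac12+i\gamma$, we claim that
\begin{equation}\label{count}
N(y):=\sum_\gamma\frac1{1+((\gamma-y)\log x)^2}\ll\frac{\log(|d|(2+|y|))}{\log x}+1+|\mathcal P_y|,
\end{equation}
where $\mathcal P_y$ is a prime sum of length $x$ and variance $O(1)$.

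To see this, let $\phi_0(u)=(\sin(u/2)/(u/2))^2$ and $\phi(u)=\phi_0(u)+\phi_0(u-\pi)$, so that $\phi(u)\asymp1/(1+u^2)$. Apply the explicit formula \cite[Theorem 5.12]{IK} to $\phi((\gamma-y)\log x)$. The archimedean term gives the first term of \eqref{count}. Only prime powers $n\leq x$ occur, with weights $O(\Lambda(n)/(\sqrt n\log x))$. The primes give $\mathcal P_y$, and the higher powers give $O(1)$.

\begin{proof}[Proof of Lemma \ref{expmoment}]
Multiply \eqref{Selberg} by $\delta$. A non-trivial zero contributes at most
\[
\delta x^{-\delta}\min\Big\{\frac1{|s-\rho|},\frac2{|s-\rho|^2\log x}\Big\}\ll\frac1{1+((\gamma-y)\log x)^2},
\]
because $|s-\rho|\geq\delta$ and $\delta x^{-\delta}\log x\leq1$. The higher prime powers contribute $O(1)$. The real and imaginary parts of the sum over primes have variance at most $\delta^2\sum_p(\log p)^2p^{-1-2\delta}\ll1$. Thus
\[
T_d(z)\ll\frac{\log(|d|(2+|y|))}{\log x}+1+|\mathcal P_1|+|\mathcal P_2|+|\mathcal P_3|,
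\]
with three prime sums of length $x^2$ and variance $O(1)$. The choice $x=2$ gives the pointwise bound.

Now let $|z|\leq D$ and let $V$ be large. If $T_d(z)>V$ for some $|d|\leq D$, then $V\ll\log D$. Choose $\log x=C\log D/V$ with $C$ large. Then $x\geq2$, and $T_d(z)>V$ forces $|\mathcal P_i|\gg V$ for some $i$. By \eqref{tail} with $j=\lfloor V/(8C)\rfloor$, this happens for $O(DV^{-c_1V})$ discriminants, where $c_1>0$ is absolute. The lemma follows from
\[
\sum_{V\geq1}\exp(\lambda(V+1))V^{-c_1V}\ll\exp(\exp(C_0\lambda)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{shifted}]
Let
\[
\Delta=\log(2+|\alpha|)+\sum_\vartheta\log\min\big\{1+|\vartheta(\alpha)|^{-1},\log D\big\}.
\]
We prove, more generally, that for $1\leq r\leq2$,
\begin{equation}\label{general}
\sum_{1<|d|\leq D}\prod_i|L(\tfrac12+\alpha_i,\chi_d)|^r\ll D(\log D)^{r^2K/4+\epsilon}\exp(O_K(\Delta)).
\end{equation}
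By \eqref{Lindelof}, we may assume that $D$ is large and $|\alpha|\leq D$. Put $v=\log\log D$.

Let $2\leq x\leq\sqrt D$. Apply \eqref{mono} with $h=1/\log x$, and then integrate \eqref{Selberg} horizontally from $\frac12+\alpha_i+h$ to $+\infty$. The zeros contribute $O(1+N(\im\alpha_i))$, so
\begin{equation}\label{upper}
\log|L(\tfrac12+\alpha_i,\chi_d)|\leq\re\sum_{2\leq n\leq x^2}\frac{\Lambda_x(n)\chi_d(n)}{n^{1/2+\alpha_i+h}\log n}+O\Big(\frac{\log D}{\log x}+|\mathcal P_{\im\alpha_i}|\Big).
\end{equation}

For $\re z\geq0$ and $x'\leq D$, the prime number theorem gives
\[
\sum_{p\leq x'}p^{-1-z}\ll\log\min\{1+|z|^{-1},\log D\}+\log(2+|z|).
\]
By partial summation, the squares of primes in \eqref{upper} contribute $O(\Delta+\log v)$, where $\log v$ accounts for the primes dividing $d$. After summing over $i$, the primes give a prime sum $\mathcal P$ with $|c_p|\leq|\re\sum_ip^{-\alpha_i}|$. Since $|\alpha_i+\overline{\alpha_j}|\geq|\alpha_i-\alpha_j|$, its variance is at most
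\[
v_0:=\epsilon v+\frac12\sum_{i,j}\re\sum_{p\leq D}\big(p^{-1-\alpha_i-\alpha_j}+p^{-1-\alpha_i-\overline{\alpha_j}}\big)\leq\Big(\frac K2+\epsilon\Big)v+O(\Delta).
\]
Note also that $\epsilon v\leq v_0\ll v$.

Put
\[
U_d=\sum_i\log|L(\tfrac12+\alpha_i,\chi_d)|-C(\Delta+\log v)
\]
with $C$ large. We count the $d$ with $U_d>V$, where $V\geq\epsilon v$. By \eqref{upper} with $x=2$, we may assume that $V\ll\log D$. Choose $\log x=C\log D/(\epsilon V)$. Then $U_d>V$ forces either $\mathcal P>(1-2\epsilon)V$, or $|\mathcal P_{\im\alpha_i}|\gg\epsilon V$ for some $i$.

By \eqref{tail} with $j=\lfloor\epsilon V/(8C)\rfloor$, a prime sum of length $x^2$ and variance $O(\sqrt V)$ is $\gg\epsilon V$ for only $O(DV^{-c_2V})$ discriminants, where $c_2=c_2(\epsilon)>0$. This applies to the sums $\mathcal P_{\im\alpha_i}$, and to all of $\mathcal P$ if $V>v^2$. It also applies to the part of $\mathcal P$ with $p>D^{1/v^4}$, whose variance is $O(\log v)$.

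For the remaining part, with $V\leq v^2$, we use \eqref{tail} with $j=\lfloor(1-3\epsilon)^2V^2/(2v_0)\rfloor\ll v^3$. Altogether,
\[
\#\{1<|d|\leq D:U_d>V\}\ll D\exp\Big(-\frac{(1-3\epsilon)^2V^2}{2v_0}\Big)+DV^{-c_2V}.
\]
Integrating against $\exp(rV)$ gives
\[
\sum_{1<|d|\leq D}\exp(rU_d)\ll D\exp(r\epsilon v)+D\sqrt{v_0}\exp\Big(\frac{r^2v_0}{2(1-3\epsilon)^2}\Big),
\]
and \eqref{general} follows after rescaling $\epsilon$.
\end{proof}

\end{document}
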